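\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newcommand{\eps}{\varepsilon}

\title{The asymptotically optimal connectivity of minimal counterexamples to Hadwiger's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is \emph{$k$-contraction-critical} if it has chromatic number $k$ and all its proper minors are $(k-1)$-colorable. We prove that every such graph, and hence every minimal $k$-chromatic counterexample to Hadwiger's Conjecture, is $(1-o(1))k$-connected. The constant $1$ is best possible. Earlier linear bounds, such as the bound $k/8$ of Kawarabayashi and Yu, rest on minimum degree conditions for knitted graphs, and no such condition can give more than $2k/3$. We show instead that an obstruction to knitting is a reducible configuration.
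\end{abstract}

\section{Introduction}

A graph $G$ is \emph{$k$-contraction-critical} if $\chi(G)=k$ and every proper minor of $G$ is $(k-1)$-colorable. Hadwiger's Conjecture says that $K_k$ is the only example. This is true for $k\le 6$~\cite{W37,RST93}. The conjecture was recently disproved for large $k$~\cite{O26}, while its linear relaxation was proved by Norin and Steiner~\cite{NS26}. So minimal counterexamples exist, and one would like to know their structure.

Their connectivity has been studied for a long time. Dirac~\cite{D60} and Mader~\cite{M68} showed that non-complete $k$-contraction-critical graphs are $5$-connected for $k\ge5$ and $7$-connected for $k\ge 7$, respectively; see~\cite{LLRY25} for extensions. Toft~\cite{T72} showed that they are $k$-edge-connected. The first linear bound on the vertex connectivity, $\lceil 2k/27\rceil$, is due to Kawarabayashi~\cite{K07}. Kawarabayashi and Yu~\cite{KY26} proved $\lceil k/8\rceil$, a bound announced in~\cite{LRY19}, and Rolek~\cite{R18} reports a bound $\lceil k/6\rceil$ of Chen, Hu and Song. We determine the correct constant.

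\begin{theorem}\label{main}
For every $\eps>0$ and all sufficiently large $k$, every $k$-contraction-critical graph has connectivity at least $(1-\eps)k$.
\end{theorem}

This is asymptotically sharp even among non-complete graphs. Joining a clique to one fixed counterexample gives a $k$-chromatic graph with no $K_k$-minor and only $k+O(1)$ vertices, and this graph has a non-complete $k$-contraction-critical minor. We do not obtain exact $k$-connectivity, and our threshold for $k$ is very large.

\begin{definition}[\cite{BT96,KY26}]
A \emph{knit} for a partition $S_1,\dots,S_t$ of $S\subseteq V(G)$ is a family of disjoint connected subgraphs $C_i\supseteq S_i$. The pair $(G,S)$ is \emph{knitted} if every partition of $S$ has a knit. The vertices of $S$ are \emph{terminals}.
\end{definition}

The argument of~\cite{KY26} knits a cutset of size $\ell$ on each side, using only connectivity and the minimum degree $k-1$. This cannot work beyond $\ell\approx 2k/3$: in $K_{3r-1}$ minus a matching of size $r$, the $r$ non-adjacent pairs cannot be joined disjointly. Our structural result uses criticality itself.

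\begin{theorem}\label{side}
Let $\eps>0$, let $k$ be sufficiently large, and let $G$ be $k$-contraction-critical. Let $S_0$ be a minimum cutset of $G$, with $\ell=|S_0|\le(1-10\eps)k$. Let $X_0$ be the union of some, but not all, components of $G-S_0$, and put $G_0=G[X_0\cup S_0]$. Then $(G_0,S_0)$ is knitted.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
We argue as in~\cite{KY26}. Suppose that such a cutset $S_0$ exists. Partition it greedily into maximal independent sets, so that any two parts are adjacent. Contract a knit for this partition in $G_0$, and delete the rest of $X_0$. Coloring this proper minor gives a $(k-1)$-coloring of $G-X_0$ whose color classes on $S_0$ are exactly the parts. The other side of $S_0$ gives such a coloring of $G_0$. After a permutation of colors the two colorings agree on $S_0$, so $\chi(G)<k$, a contradiction. As $\eps$ is arbitrary, the theorem follows.
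\end{proof}

Section~\ref{tools} collects tools. Section~\ref{frac} contains the main idea. If a knit fails fractionally, then linear programming duality covers the side by almost shortest paths and trees, and cutting these at the right places gives a minor all of whose colorings extend. Section~\ref{small} deduces Theorem~\ref{side} when $X_0$ contains a set of $O(k)$ vertices with few neighbors. Sections~\ref{pieces} and~\ref{large} treat the remaining case.

\section{Preliminary results}\label{tools}

We keep the notation of Theorem~\ref{side}. We write $a\ll b$ when $a$ is sufficiently small in terms of $b$ and all earlier constants, and we omit inessential rounding. The set $N(A)$ consists of the neighbors of $A$ outside $A$, and $N[A]=A\cup N(A)$. In a digraph, $\partial A$ is the set of in-neighbors of $A$ outside $A$. A \emph{cut} of order $|R|$ is a partition $(A,R,B)$ of the vertex set with no edge between $A$ and $B$. We use the standard inequalities
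\begin{align}
|\partial(A\cap B)|+|\partial(A\cup B)|&\le|\partial A|+|\partial B|,\label{sub}\\
|N(A-N[B])|+|N(B-N[A])|&\le |N(A)|+|N(B)|.\label{posi}
\end{align}
Both hold for the contribution of each vertex separately.

A graph of average degree at least $4r$ has an $r$-connected subgraph~\cite{M72a}. In a $10r$-connected graph any $r$ disjoint pairs are joined by disjoint paths~\cite{TW05}. Giving each terminal two private neighbors, we see that any $r$ vertices of an $11r$-connected graph are knitted.

\begin{lemma}\label{minor}
If $G_0$ has a minor of average degree at least $48k$, then $(G_0,S_0)$ is knitted.
\end{lemma}

\begin{proof}
This is the contraction argument of~\cite{RS95,BT96}. Let $H$ be a $12k$-connected minor of $G_0$. We show by induction that $(\Gamma,S)$ is knitted whenever $|S|=\ell$ and $\Gamma$ has disjoint non-empty sets $B_v$, $v\in V(H)$, such that:
\begin{enumerate}
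\item[(i)] $B_v$ is connected, or each of its components meets $S$;
\item[(ii)] if $uv\in E(H)$, then $B_u$ and $B_v$ are adjacent or both meet $S$;
\item[(iii)] every cut $(A,R,B)$ with $S\cap B=\emptyset$ and some $B_v\subseteq B$ has order at least $\ell$.
\end{enumerate}
Suppose that such a cut has order $\ell$ and $A\ne\emptyset$. The sets avoiding $S\cup R$ all lie in $B$, by the connectivity of $H$. Every other set is adjacent to one of them, and so meets $R$. Link $S$ to $R$ by Menger's Theorem and apply induction to $(\Gamma-A,R)$.

If there is no such cut, then contracting an edge in a set $B_v$ that avoids $S$ preserves (iii). So we may assume that these sets are single vertices. They span an $11k$-connected graph, to which $S$ is linked by $\ell$ disjoint paths.
\end{proof}

\subsection*{Regularity}
By the degree form of the Regularity Lemma~\cite{KS96}, every large $n$-vertex graph has a \emph{$\beta$-clean} spanning subgraph $J$, in which each vertex has lost at most $2\sqrt\beta n$ edges. This means that $V(J)$ is partitioned into a set $V_0$ of size at most $\beta n$ and boundedly many independent \emph{clusters} of equal size. Two clusters either span no edge of $J$, or are \emph{adjacent} and form a $\beta$-regular pair of density at least $\sqrt\beta$.

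A cluster is \emph{heavy} for a set $A$ if at least a $\beta$-fraction of it lies in $A$. For some $\rho=\rho(\beta)>0$ we have:
\begin{itemize}
\item[(R)] At most $2\beta n$ vertices of $A$ lie outside heavy clusters. All but $\beta n$ vertices in the clusters adjacent to heavy clusters have at least $\rho n$ neighbors in $A$.
\end{itemize}

A \emph{frame} is a graph $H$ on $Y\cup Q\subseteq V(J)-V_0$, where $Y\cap Q=\emptyset$. Its edges are the edges of $J[Y\cup Q]$ that meet $Y$, together with an oriented forest of \emph{loose} edges whose components have bounded size. Fix a set $O\subseteq Q$ that meets no loose edge. The components of the forest outside $O$, including single vertices, are \emph{cells}. Two cells have the same \emph{type} if some isomorphism between them preserves orientations, clusters and membership in $Y$. There are boundedly many types. A \emph{$\pi$-sample} is a union of cells that contains $\pi m+o(n)$ of the $m$ cells of each type.

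\begin{lemma}\label{copy}
Let $W$ be a $\pi$-sample, and let $(A,R,B)$ partition $W\cup O$ so that no edge of $J\cap H$ joins $A$ and $B$. Then $V(H)$ has a partition $(\hat A,\hat R,\hat B)$ with the same property, such that the following hold.
\begin{enumerate}
\item[(a)] Each loose edge between $\hat A$ and $\hat B$ is a copy of a loose edge between $A$ and $B$, with the same orientation. If $A\subseteq Y$, then $\hat A\subseteq Y$.
\item[(b)] Up to an error $5\beta n/\pi$, each of the three sets has as many vertices in $O$ as its original, and $1/\pi$ times as many in $Y$ and in $Q-O$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each of $A\cap Y$, $A\cap Q$, $B\cap Y$ and $B\cap Q$, move into $R$ its vertices outside its heavy clusters. Then let each cell independently copy the partition of a random cell of its type in $W$. Types not represented in $W$ go into $\hat R$. An edge of $J\cap H$ between $\hat A$ and $\hat B$ would give adjacent heavy clusters, and hence such an edge between $A$ and $B$. The counts are concentrated, since cells have bounded size.
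\end{proof}

\subsection*{Critical arcs}
The next lemma adapts ideas of Mader~\cite{M72b} and Lov\'asz~\cite{L73}. Let $\Sigma\subseteq X$ be vertex sets in a digraph, and suppose that $|\partial A|\ge\kappa$ for every $A\subseteq X$ meeting $\Sigma$. Such a set is \emph{tight} if $|\partial A|=\kappa$. An arc with head in $\Sigma$ is \emph{critical} if deleting it destroys this hypothesis. If two tight sets meet in $\Sigma$, then equality holds in \eqref{sub}, and their intersection is tight. So the head $v$ of a critical arc lies in a smallest tight set $A_v$.

\begin{lemma}\label{tight}
Let $uv$ be critical.
\begin{enumerate}
\item[(a)] $u\notin A_v$, and $v$ is the only out-neighbor of $u$ in $A_v$.
\item[(b)] If another critical arc enters $v$, then $A_v\cap\Sigma=\{v\}$.
\item[(c)] If $B$ is tight, meets $A_v$ in $\Sigma$, and $u\in B\cup\partial B$, then $v\in B$.
\end{enumerate}
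\end{lemma}

\begin{proof}
Part (a) holds for some tight set containing $v$, and hence for $A_v$. In (b), the set $A_v-v$ has at most $\kappa-2+1$ in-neighbors. In (c), equality at $u$ in \eqref{sub} gives $u\in\partial(A_v\cap B)$, and (a) applies.
\end{proof}

\subsection*{Rounding}
We use Kahn's form of the Frankl--R\"odl--Pippenger theorem.

\begin{theorem}[Kahn~\cite{Ka96}]\label{kahn}
For all $L$ and $\tau>0$ there is $a>0$ such that the following holds for large $n$. Let $x$ be a fractional matching in an $n$-vertex hypergraph whose edges have size at most $L$ and values $c_e\in[0,L]$. If the edges containing any two given vertices have total weight at most $a$, then some matching has value at least $\sum c_ex_e-\tau n$.
\end{theorem}

\begin{lemma}\label{blocks}
Suppose that we are given $O(k)$ \emph{blocks}. Each has boundedly many \emph{pieces} and a random set of its pieces, its \emph{configuration}, which contains the piece $P$ with probability $\pi(P)$. Consider edges of bounded size, made of pieces from distinct blocks, with weights $x_e\ge0$ and bounded values $c_e\ge0$. Suppose that the weight at each $P$ is at most $\pi(P)$, and that the edges using any two given blocks have weight $o(1)$. Then there are configurations, and disjoint edges made of their pieces, of total value at least $\sum c_ex_e-o(k)$.
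\end{lemma}

\begin{proof}
Fix a small $\tau>0$. Discarding the pieces with $\pi(P)<\tau$ loses $O(\tau k)$. Choose the configurations independently, and give each surviving edge the weight $x_e/\prod_{P\in e}\pi(P)$. This preserves the expected value. Given that $P$ occurs, its load has mean at most $1$. It has variance $o(1)$, since each other block influences it by $o(1)$ and these influences have bounded sum. Delete the edges at pieces of load above $1+\tau$, rescale, and apply Theorem~\ref{kahn}.
\end{proof}

\subsection*{Completing a knit}
A \emph{partial knit} for a partition of $S$ is a family of disjoint trees that cover $S$, each meeting exactly one part and having its leaves in $S$. Its \emph{defect} is the number of trees minus the number of parts.

A \emph{$d$-reservoir} is a subgraph $W$ of average degree at least $16d$ in which any two sets of $3d$ vertices are joined by $d$ disjoint paths. A vertex is \emph{safe} if it has at least $4d$ neighbors in $W$. If the tree of a terminal contains a safe vertex, we fix a nearest one and call it the \emph{anchor} of that terminal.

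\begin{lemma}\label{complete}
Let $W'$ arise from a $d$-reservoir $W$ by deleting at most $d/4$ vertices and then some isolated vertices. Take a partial knit of defect $f$ that avoids $W'$. Let $\mu$ assign distinct safe neighbors outside $S$ to the unsafe terminals. Let $U$ be a set of unsafe terminals that contains
\begin{enumerate}
\item[(i)] a terminal of each tree that has no safe vertex and is not the only tree of its part, and
\item[(ii)] every terminal whose anchor lies in $\mu(U)$.
\end{enumerate}
Suppose that $f+\sum_{u\in U}(1+\deg\mu(u))\le d/10$, where degrees are taken in the trees and are $0$ outside them. Then there is a knit within the trees, $\mu(U)$ and $W'$.
\end{lemma}

\begin{proof}
For each $u\in U$, remove $\mu(u)$ from its tree and attach it to $u$. Discard the components without terminals. The defect is now at most $d/10$. Each tree that is not the only tree of its part contains a safe vertex, because every terminal outside $U$ keeps the path to its anchor. Choose one safe vertex in each of these at most $d/5$ trees.

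The graph $W$ has a $4d$-connected subgraph $L$, and $L'=(L\cap W')-\mu(U)$ is $3d$-connected. A safe vertex cannot be separated from $L$ by fewer than $d$ vertices of $W$. By Menger's Theorem, the chosen vertices are therefore linked to $L'$ through $W'-\mu(U)$. Finish the knit in $L'$.
\end{proof}

\section{Fractional knits and reducible configurations}\label{frac}

A \emph{network} is a graph $H$ on $S\cup X$, where $S$ is independent, $|S|\le k$ and $|X|\le Ck$, together with a partition of $S$ into parts of size at most $p$. Some edges are designated \emph{loose}. They form a forest whose components have at most $b$ vertices and at most one terminal each. The \emph{block} of a part $U$ is the union of the components that meet $U$. Every other component is a block by itself.

Fix $K>1$. An \emph{option} for $U$ is a set $T\subseteq X$ of size at most $K$ with the following properties. The set $U\cup T$ meets each component in the block of $U$ in a subtree, and meets each other block in at most one subtree. Let $j(T)$ be the number of these other blocks. Let $f(U,T)+1$ be the number of components of $H[U\cup T]$ that meet $U$. Define $v(K)$ as the minimum of $\sum x_{U,T}f(U,T)$ subject to
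\[
\sum_Tx_{U,T}=1,\qquad \sum_{U,\,T\ni z}x_{U,T}\le1\quad(z\in X),\qquad 0\le x_{U,T}\le Kk^{-j(T)} .
\]

Take optimal dual variables $\lambda_U$ and $w(z)\ge0$ for the first two families of constraints. Put $c(U,T)=w(T)+f(U,T)$, and call $T$ \emph{cheap} for $U$ if $c(U,T)<\lambda_U$. By complementary slackness, cheap options attain their upper bounds, options in use have $c(U,T)\le\lambda_U$, and vertices of positive weight have load $1$. In particular, the empty option is not cheap. Hence
\begin{equation}\label{dual}
0\le\lambda_U\le|U|-1,\qquad \sum_{T\text{ cheap}}k^{-j(T)}\le \frac1K,\qquad v(K)+w(X)\le\sum_U\lambda_U\le k .
\end{equation}

Let $z\in A\subseteq X$. A vertex outside $A$ is \emph{attached} to $A$ if it is adjacent to $z$, is joined to $A$ by a loose edge, or has at least $2\rho k$ neighbors in $A$. We call $z$ a \emph{$(\rho,\tau)$-sink} if at least $|S|-\tau k$ vertices are attached to every such $A$.

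\begin{lemma}\label{fan}
\begin{enumerate}
\item[(a)] There is a partial knit of defect at most $v(K)+o(k)$.
\item[(b)] If $\Sigma$ is a set of at least $\rho k$ $(\rho,\tau)$-sinks and $1/K\ll\rho,\tau,1/C,1/b,1/p$, then $v(K)\le2\tau k+k\,w(\Sigma)/|\Sigma|$.
\item[(c)] Suppose that the non-loose edges of $H$ are the edges of a $\beta$-clean $n$-vertex graph on $V(H)$ that meet $X$, where the clean graph may have further vertices and $n\ge k$. If $|N(A)|\ge|S|-\tau k$ whenever $z\in A\subseteq X$, then $z$ is a $(\rho,\tau+4\beta n/k)$-sink for some $\rho=\rho(\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Subtrees of a tree, weighted with load at most $1$ at each vertex, are the marginals of a random family of disjoint subtrees. To see this, root the tree and assign subsets of $[0,1]$ greedily, in order of the top vertices. In the block of $U$, first choose the trace of the option of $U$, regarded as one piece, and then complete each component conditionally. The upper bounds on $x$ give weight $O(1/k)$ to each pair of blocks. Apply Lemma~\ref{blocks} with values $|U|-1-f(U,T)$.

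(b) Fix $z\in\Sigma$ and grow a set from $\{z\}$, starting at time $0$. Let $a(u)$ be the time at which $u$ becomes attached. A vertex $u\in X$ joins the set at time $a(u)+w(u)$. At any time $t$, the number of terminals with $a(s)>t$ is at most $\tau k$ plus the number of $u\in X$ with $a(u)\le t<a(u)+w(u)$. Integrating over $[0,1]$ gives
\[
\sum_{s\in S}\min(a(s),1)\le w(X)+\tau k .
\]

From each $s$ with $a(s)<1$, walk back to $z$, following the reason for each attachment. In the third case, step to a random one of the $\rho k$ neighbors that joined first. This lowers the position in the joining order by at least $\rho k$. So the walk has bounded length, and its interior has weight at most $a(s)$.

Choose $z\in\Sigma$ at random, and let $T_U$ consist of $z$ and the interiors of the walks from $U$. With probability $1-o(1)$, the random choices lie in distinct blocks other than that of $U$, and then $T_U$ is an option. Any given option $T$ arises in this way with probability $O(k^{-j(T)})$, uniformly in $K$. By \eqref{dual}, $\mathbb E\,c(U,T_U)\ge\lambda_U-\tau$. On the other hand,
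\[
c(U,T_U)\le w(z)+\sum_{s\in U}\min(a(s),1).
\]
Sum over $U$ and use \eqref{dual} again.

(c) Apply the hypothesis to $z$ together with the part of $A$ in heavy clusters, and use (R).
\end{proof}

The next theorem is the only place where we need more from criticality than the minimum degree. Comparing the weights of the two color classes of an odd path goes back to Reed and Seymour~\cite{RS98}. Kempe chains across a cutset were used in~\cite{M68,LLRY25}.

\begin{theorem}\label{reduce}
Let $\delta\ll\rho,\xi,\eps,1/C,1/p$ and $\tau\le\xi/4$. Let $H$ be $G[S\cup X]$ without the edges inside $S$. Suppose that $H$ is a network with no loose edges, whose parts are independent in $G$, and in which $X\neq\emptyset$ consists of $(\rho,\tau)$-sinks. Suppose also that there is a set $S^+\supseteq S$, disjoint from $X$, with $|S^+|\le(1-3\eps)k$, such that each vertex of $X$ has at most $\delta k$ neighbors outside $X\cup S^+$. Then $H$ has a partial knit of defect at most $2\xi k$.
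\end{theorem}

\begin{proof}
Suppose not. Then $v(K)>\xi k$ for every fixed $K$. We will $(k-1)$-color $G$. Put
\[
L=\lceil2p/\xi\rceil,\quad N=\lceil10/\eps\rceil,\quad I=\lceil10L/\eps\rceil,\quad \Gamma=(10pN)^{I+1},
\]
and take $\zeta\ll1/\Gamma$. We may assume that $\rho\le\zeta$. Since $v$ is non-increasing and lies in $[0,k]$, a rapidly growing sequence of length about $1/\zeta$ contains $K,K'$ with
\[
\delta\ll1/K'\ll1/K\ll\rho\qquad\text{and}\qquad v(K)-v(K')\le\zeta k .
\]
Let $x$ be optimal for $K$. Let $w$, $\lambda_U$ and the word ``cheap'' refer to $K'$. Call a vertex \emph{light} if its weight is less than $\xi/2$. By Lemma~\ref{fan}(b), fewer than $\zeta k$ vertices of $X$ are light. Terminals are given weight $0$.

\smallskip\noindent\textbf{Step 1: Almost optimal options.}
Call an option $T$ for $U$ \emph{good} if:
\begin{enumerate}
\item[(G1)] $T$ has no light vertex, and $c(U,T)\le\lambda_U+\sqrt\zeta$; in particular $|T|\le L$;
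\item[(G2)] for all $T'\subseteq T$ and $0\le j\le NL$, at most $k^j/\sqrt{K'}$ sets $Q\subseteq X-T'$ of size $j$ make $T'\cup Q$ cheap.
\end{enumerate}
By \eqref{dual},
\[
\sum x_{U,T}\bigl(c(U,T)-\lambda_U\bigr)+\sum_{z\in X}w(z)\bigl(1-\mathrm{load}(z)\bigr)\le\zeta k .
\]
The negative terms total at most $pkK/K'\le\zeta k$ in absolute value. So the options that violate (G1) have total weight at most $3\sqrt\zeta k$. By \eqref{dual} and $K'\gg K$, those that satisfy (G1) but not (G2) have weight at most $\zeta k$. Non-light vertices have weight at least $\xi/2$, so the good options fractionally cover all but $O(p\sqrt\zeta/\xi)k$ of $X$.

A \emph{group} of a good option is a component of $H[U\cup T]$ that meets $T$. By (G1), and (G2) with $j=0$, deleting any vertex of $T$ separates two terminals of its group. A group with $n$ terminals is \emph{simple} if it has an $n$-coloring in which all its terminals have the same color. A \emph{sun} is a clique $x_1,\dots,x_n$, where $n\ge3$, with a pendant terminal $s_i$ at each $x_i$.

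\begin{claim}
Every group is simple, an induced path of odd length between two terminals, or a sun.
\end{claim}

\begin{proof}
This is clear for $n=2$, so let $n\ge3$. By minimality, each vertex of a $2$-connected block of the group leads to a terminal of its own. So such a block has at most $n$ vertices. Hence the non-terminals are $(n-1)$-colorable unless they contain $K_n$. In that case, minimality shows that the group is this clique with a path from each of its vertices to a terminal. If some path has length at least $2$, give its end in the clique the color of the terminals, and extend the coloring along the paths.
\end{proof}

\noindent\textbf{Step 2: Branch sets.}
For an odd path $s=v_0,v_1,\dots,v_{2m+1}=t$, put
\[
g(a)=\sum_{i\le a,\ i\text{ odd}}w(v_i)-\sum_{i>a,\ i\text{ even}}w(v_i).
\]
This function increases with $a$. The \emph{imbalance} of the path is the least value of $|g(a)|$ over odd $a<2m$. The imbalance of a sun is $\max w(x_i)-\min w(x_i)$.

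Choose $\theta=\sqrt\zeta\,\Gamma^j$, with $0\le j\le10pC/\eps$, so that the options having a group with imbalance in $(\theta,\Gamma\theta]$ cover at most $\eps k/10$ of $X$. Discard these options. Note that $\Gamma\theta\ll\xi$. A group is \emph{balanced} if its imbalance is at most $\theta$.

Each simple group will be a branch set. In the other groups we define \emph{exposed} terminals $s$. Each has a branch set $B_s$, an independent set $K_s$ with $s\in K_s\subseteq B_s$, an independent set $E_s\subseteq X$ disjoint from $B_s$, and a number $r_s$.

\emph{Paths.} If the path is balanced, choose an odd $a$ with $|g(a)|\le\theta$. Otherwise choose an even $a\in[0,2m]$ with $g(a-1)<0<g(a+1)$, ignoring an inequality whose index is outside $[0,2m]$. Put $B_s=\{v_0,\dots,v_a\}$, and let $B_t$ be the rest of the path. Let $K_s$ and $E_s$ consist of the even vertices inside and outside $B_s$, respectively. Let $r_s$ be the weight of the odd vertices before the first vertex of $E_s$, and let $F_s$ be the set of odd vertices after it, including $t$. The definitions for $t$ are symmetric. If $E_s=\emptyset$, then $s$ is not exposed; we treat $B_s$ as a simple group with one terminal, in which only $K_s$ has to be colored.

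\emph{Suns.} In a balanced sun, put $B_{s_i}=\{s_i,x_i\}$, $K_{s_i}=\{s_i\}$, $E_{s_i}=\{x_{i+1}\}$ and $r_{s_i}=w(x_i)$, with cyclic indices. In an unbalanced sun, let $x_1$ be heaviest and $x_2$ lightest. Only $s_1$ is exposed, with $B_{s_1}=K_{s_1}=\{s_1\}$, $E_{s_1}=\{x_2\}$ and $r_{s_1}=w(x_1)$. The rest of the sun is one branch set. We treat it as a simple group with $n-1$ terminals in which $x_2$ need not be colored; the vertex $x_1$ takes the color of the terminals.

In all cases,
\begin{equation}\label{margin}
r_s-w(E_s)\ge-\theta,\qquad\text{and}\qquad r_s-w(E_s)>\Gamma\theta\ \text{ in unbalanced groups.}
\end{equation}
In a balanced group put $D_s=B_s-K_s$. Then $r_s=w(D_s)$, and $D_s=E_{s^-}$, where $s\mapsto s^-$ is a cyclic permutation of the terminals of the group.

\smallskip\noindent\textbf{Step 3: Substitutes, and a disjoint family of options.}
A \emph{$\vartheta$-substitute} for an exposed terminal $s$ is a tuple of distinct non-light vertices of $X$, of the following form. It has an \emph{active set} $\hat E$.
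\begin{itemize}
\item For a path, it is an independent set $\hat E$ of size $|E_s|$, listed in any order, such that $\hat E\cup F_s$ is connected and $|w(\hat E)-w(E_s)|\le\vartheta$.
\item For $s=s_i$ in a sun, it is a path $u_{i+1},\dots,u_{i+n-1}$ such that $u_j$ is adjacent to $s_j$ and $|w(u_j)-w(x_j)|\le\vartheta$ for each $j$. Here $\hat E=\{u_{i+1}\}$.
\end{itemize}
A family of tuples of length $j$ has \emph{density} equal to its size divided by $k^j$. Take $1/K'\ll\eta_0\ll1/K$, and put $\eta_{i+1}=\eta_i^3$ and $\theta_i=(10pN)^i\theta$.

Let $y:X\to[0,1]$ have values in $\zeta\mathbb Z$. Let $u_i(s)$ be the largest $u\ge0$ for which the $\theta_i$-substitutes with $y(\hat E)\ge u$ have density at least $\eta_i$. Put $u_i(s)=0$ if there is no such $u$. Call $s$ \emph{$y$-bad} if the $\theta_0$-substitutes with $y(\hat E)\ge y(E_s)$ have density less than $\eta_0$.

The options with a $y$-bad terminal have total weight $O(\eta_0k)$, with a constant independent of $\eta_0$. Indeed, the group itself supplies a substitute for $s$. Fix the rest of the option, the roles of its vertices, and the weights of the replaced vertices to precision $\theta/L$. The possible completions are then substitutes for one another. So the bad ones, which come first in decreasing order of $y$, have density at most $\eta_0$. Now use $x_{U,T}\le Kk^{-|T|}$.

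Choose a constant $\Delta$ with $\eta_0\ll1/\Delta\ll\zeta$. Keep each non-empty good option independently with probability $\Delta x_{U,T}$, and give it weight $1/\Delta$. For fixed $y$, the probability of keeping $\zeta k$ options with a $y$-bad terminal is at most $O(\Delta\eta_0/\zeta)^{\zeta k}$. This beats the number $(1+1/\zeta)^{Ck}$ of functions $y$.

Regard an option as an edge consisting of its part and its vertices. Each load has variance at most $1/\Delta$, and the expected number of pairs of kept edges with two common elements is $O(1)$. After deleting these pairs and the edges at overloaded elements, we may apply Theorem~\ref{kahn}. We obtain disjoint good options, at most one for each part, which cover all but $\eps k/2$ vertices of $X$. For every $y$, at most $\zeta k$ of them have a $y$-bad terminal. We fix these options, and let $E$ be the union of their sets $E_s$.

\smallskip\noindent\textbf{Step 4: One color class.}
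Contract the branch sets and delete the rest of $X$. A $(k-1)$-coloring of this proper minor gives a coloring $\varphi$ of $G-X$. Branch sets of the same color are anticomplete. No vertex of a branch set has a neighbor of the same color outside $X$ and that branch set.

A vertex of $X$ \emph{forbids} the colors of its neighbors outside $X\cup S^+$. A color used on $S^+$ is \emph{ordinary} if it appears there at most $N$ times, only on exposed terminals, and is forbidden by at most $\sqrt\delta k$ vertices. We will color $X$ with the colors on $S^+$ and with some \emph{new} colors, which are assigned actual values at the end.

A \emph{class} is either the set of terminals of an ordinary color, or a single exposed terminal of another color. A class $Z$ receives $|Z|$ colors: its own color if this is ordinary, and new colors for the rest. A \emph{plan} for $Z$ extends $\varphi$, using these colors, to
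\begin{itemize}
\item all the sets $K_s$ with $s\in Z$;
\item some \emph{absorbed} vertices in the sets $D_s$ with $s\in Z$; and
\item at most $NL$ further \emph{free} vertices of $X$.
\end{itemize}
There is always a trivial plan, which colors only the sets $K_s$. A random plan is \emph{spread} if any $j\le2$ given vertices are free with probability at most $\eta_I^{-2N}k^{-j}$.

\begin{claim}\label{plan}
Fix $y$ and $i<I$. For exposed $s$ put
\[
h(s)=\begin{cases}u_i(s)+y(D_s)-u_{i+1}(s^-)&\text{in a balanced group,}\\ u_i(s)&\text{otherwise.}\end{cases}
\]
Suppose that no member of $Z$ lies in an option with a $y$-bad terminal. Then $Z$ has a spread random plan whose absorbed and free vertices have total $y$-weight at least $\sum_{s\in Z}h(s)$.
\end{claim}

\begin{proof}
Since $s^-$ is not $y$-bad, we have $h(s)\le u_i(s)$. For each $s\in Z$, choose independently a random $\theta_i$-substitute with $y(\hat E_s)\ge u_i(s)$. By (G2) and the choice of $K'$ and $\delta$, with probability at least $0.9$ the choice is \emph{generic} in the following sense:
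\begin{itemize}
\item the substitutes are disjoint from each other and from the options of members of $Z$;
\item none of their vertices forbids the color of $Z$, if it is ordinary;
\item no subset of the union of the substitutes and the option of a member of $Z$ is cheap for the part of that member.
\end{itemize}
By (G1), in a generic choice the terminals of a group cannot be connected by vertices of its option and of the substitutes with a saving of more than $\sqrt\zeta$. In particular, $K_s\cup\hat E_s$ is independent, since an edge inside it would save at least $\xi/2-p\theta_i$.

For distinct $s,t\in Z$, write $s\to t$ if there is a path from $t$ to $\hat E_t$ with interior in $K_t\cup\hat E_s$. This path and the substitute of $t$ connect the terminals of the group of $t$, together with $F_t$ when the group is a path. Comparing weights gives
\begin{equation}\label{arrow}
w(E_s)-r_t\ge-3p\theta_i .
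\end{equation}
The right side increases by $\xi/2$ if the path misses a vertex of $K_t\cup\hat E_s$.

\emph{Case 1: with probability at least $1/2$, the choice is generic and some $s\in Z$ has no outgoing arrow.} Condition on this event. For $t\in Z-s$, let $Q_t$ be the component of $G[K_t\cup\hat E_s]$ that contains $t$. It has no neighbor in $\hat E_t$. Give the first color of $Z$ to
\[
K_s\cup\Bigl(\hat E_s-\bigcup_tQ_t\Bigr)\cup\bigcup_t(K_t\cap Q_t),
\]
and give a new color to $(K_t-Q_t)\cup\hat E_t\cup(\hat E_s\cap Q_t)$ for each $t$. These sets are independent, since the branch sets are anticomplete. This plan has weight at least $\sum_{t\in Z}u_i(t)$, as required.

\emph{Case 2: otherwise.} Then some fixed directed cycle on a set $Z'\subseteq Z$, with $|Z'|\ge2$, occurs in a generic choice with probability at least $N^{-2N}$. Around this cycle, the left sides of \eqref{margin} and \eqref{arrow} sum to zero. So each of them is at most $6pN\theta_i$.

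It follows that all members of $Z'$ lie in balanced groups. Moreover, for each arrow $s\to t$ of the cycle, the path uses all of $K_t\cup\hat E_s$, and $|w(\hat E_s)-w(D_t)|\le\theta_{i+1}$. The path alternates between $K_t$ and $\hat E_s$, so $|\hat E_s|=|K_t|=|D_t|$.

Hence $\hat E_s$ is the active set of a $\theta_{i+1}$-substitute for $t^-$. In a sun, this substitute is obtained by putting the vertex of $\hat E_s$ in front of the substitute of $t$ and dropping the last vertex. Any given tuple of length $j$ arises in this way with probability $O(\eta_i^{-2}k^{-j})$. So these substitutes have density at least $\eta_{i+1}$, and therefore $u_{i+1}(t^-)\ge u_i(s)$. Summing around the cycle,
\[
\sum_{s\in Z'}h(s)\le\sum_{s\in Z'}y(D_s).
\]

Give the color of $Z$ to all the sets $K_s$. Give one new color to $\bigcup_{s\in Z'}D_s$, which is independent. For each $s\in Z-Z'$, give a new color to $\hat E_s$, taken from a generic choice. This uses at most $|Z|-1$ new colors.
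\end{proof}

\noindent\textbf{Step 5: The coloring.}
For fixed $y$, the function $u_i(s)$ is non-decreasing in $i$ and at most $L$. So some $i<I$ has $\sum_s(u_{i+1}(s)-u_i(s))\le Lk/I$. Then $\sum_sh(s)\ge y(E)-\eps k/10$. Use the trivial plan for the at most $p\zeta k$ classes to which Claim~\ref{plan} does not apply.

Rounding down to multiples of $\zeta$, we conclude that for every $y:E\to[0,1]$ there are spread random plans of total expected weight at least $y(E)-\eps k/4$. By the minimax theorem, a single choice of spread random plans fractionally covers all but $\eps k/4$ of $E$.

Uncolor the free vertices outside $E$. Uncolor other free vertices at random until each load is at most $1$. Now apply Lemma~\ref{blocks}. The block of $Z$ has a piece $(Z,A)$ for each possible absorbed set $A$, and a piece for each vertex of its sets $D_s$. Its configuration consists of $(Z,A)$ and the vertices outside $A$. Each other vertex of $E$ is a block by itself. By spreadness, plans that use a block twice have total weight $o(k)$. We obtain compatible plans that color all but $\eps k/2$ vertices of $E$.

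It remains to color the simple groups. For each color of $\varphi$ that appears on simple groups, one of these groups uses that color together with $n-1$ new colors, where $n$ is its number of terminals. The other groups use $n$ new colors each. The at most $\eps k$ vertices that are still uncolored get one new color each.

A color that appears $t$ times on $S^+$ accounts for at most $t-1$ new colors. The exceptions are the colors that appear more than $N$ times or are forbidden by more than $\sqrt\delta k$ vertices, and these account for at most $t$. So the colors on $S^+$ and the new colors number at most
\[
|S^+|+k/N+C\sqrt\delta k+\eps k\le(1-\eps)k .
\]
Each new color is used on at most $2NL$ vertices, which together forbid at most $\eps k/2$ colors. We can therefore assign distinct actual colors, not used on $S^+$, to the new colors greedily. Thus $\chi(G)\le k-1$, a contradiction.
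\end{proof}

\section{Small sides are knitted}\label{small}

\begin{definition}
A \emph{$\delta$-configuration} $(X,S,H)$ is a subgraph $H$ of $G_0$ on $X\cup S$, with $\emptyset\ne X\subseteq X_0$ and $X\cap S=\emptyset$, such that:
\begin{enumerate}
\item[(i)] every non-empty $A\subseteq X$ has $|N_H(A)|\ge|S|$;
\item[(ii)] each vertex of $X$ meets at most $\delta k$ edges of $G$ that are not in $H$;
\item[(iii)] $G_0$ has $\ell$ disjoint paths from $S_0$ to $S$ that meet $X\cup S$ only at their ends.
\end{enumerate}
\end{definition}

\begin{theorem}\label{smallthm}
Let $\delta_0\ll\eps,1/C$. If there is a $\delta_0$-configuration with $|X|\le Ck$ and $|S|\le\ell+5\eps k$, then $(G_0,S_0)$ is knitted.
\end{theorem}

\begin{proof}
Choose $\xi\ll\eta\ll\sigma\ll\eps/C$.

\smallskip\noindent\textbf{Refining the configuration.}
Let $J$ be a $\beta$-clean subgraph of $H$. Replace the edges of $H$ by arcs with head in $X$. Delete arcs that are not in $J$ for as long as $|\partial A|\ge|S|$ holds for all non-empty $A\subseteq X$. Let $X^*$ be a minimal tight set. It has more than one vertex, by the minimum degree.

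If an arc outside $J$ entered $v\in X^*$, then $A_v=X^*$, and $X^*-v$ would be tight by Lemma~\ref{tight}(a). So only arcs of $J$ enter $X^*$. Choose a non-empty $X'\subseteq X^*$ minimizing $|N_J(X')|+\sigma|X'|$, and put $S'=N_J(X')$. Then
\begin{equation}\label{surplus}
|N_J(A)|\ge|S'|+\sigma|X'-A|\qquad\text{for all non-empty }A\subseteq X'.
\end{equation}
By Menger's Theorem, $S$ is linked to $S'$. So the edges of $J$ at $X'$ form a new configuration. Its parameter $\delta$ has grown by $O(\sqrt\beta C)$, and $|S'|+\sigma|X'|\le|S|+\sigma|X|$.

Repeat this $\lceil2C/\eps\rceil+1$ times, with $\delta_0\ll\beta_1\ll\beta_2\ll\dots\ll\xi$. At some step $|X-X'|\le\eps k/2$. Fix that step, put $S^+=(X\cup S)-X'$, and rename $X',S'$ as $X,S$. Now \eqref{surplus} holds in a $\beta$-clean graph $J$, and $|S|\le(1-4\eps)k$. Each vertex of $X$ has at least $3\eps k$ $J$-neighbors in $X$, and at most $\delta k$ $G$-neighbors outside $X\cup S^+$, where $\delta\ll\beta$. It suffices to knit $S$ in $G[X\cup S]$.

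\smallskip\noindent\textbf{The reservoir.}
Let $W$ be a random subset of $X-V_0$ of density $\eta$, and put $d=\sigma\eps^2\eta k/10$. We use Lemma~\ref{copy} with $Y=X-V_0$ and $O=Q=S-V_0$, and with no loose edges.

With high probability, every vertex with at least $\sigma\eps^2k$ $J$-neighbors in $X$ is safe, and $J[W]$ has average degree at least $16d$. Suppose that $J[W]$ has a cut of order less than $d$ with both sides of size at least $2d$. Then $J[X]$ has a cut $(\hat A,\hat R,\hat B)$ of order at most $2d/\eta$ with both sides non-empty. Since $|X-\hat A|\ge3\eps k$, this contradicts \eqref{surplus}. So $J[W]$ is a $d$-reservoir.

Next, every non-empty $A\subseteq X-W$ has at least $|S|-\xi k/8$ neighbors in $J-W$. For $|A|\le\eps k$ this follows from the minimum degree. Otherwise apply Lemma~\ref{copy} to the $(1-\eta)$-sample $X-V_0-W$. By \eqref{surplus} we have $(1-\sigma)|\hat R\cap X|+|\hat R\cap S|\ge|S|-O(\beta Ck)$, and $1-\sigma\le1-\eta$. By Lemma~\ref{fan}(c), every vertex of $X-W$ is a $(\rho,\xi/4)$-sink in $J-W$, and hence in $G[X\cup S]-W$.

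\smallskip\noindent\textbf{A partial knit.}
Take a partition of $S$. In each part, keep one terminal from each component of the subgraph that it induces, and make the other terminals singleton parts. So we may assume that the parts are independent. Put $p=\lceil100k/d\rceil$, and split each larger part into chunks of size between $p/2$ and $p$.

Apply Theorem~\ref{reduce} to $X-W$ and $S^+\cup W$. We get a partial knit that avoids $W$ and has defect at most $2k/p+2\xi k\le d/40$ for the original parts. All of $X$ is safe. So condition (i) of Lemma~\ref{complete} is met by a set $U_0$ of at most $4\xi k$ terminals, each isolated in a chunk of size at least two.

\smallskip\noindent\textbf{Choosing $\mu$.}
Let $F$ be a set of unsafe terminals, and let $N(F)$ denote its $J$-neighborhood in $X$. If $N(F)\ne X$, then \eqref{surplus} applied to $X-N(F)$ gives $|F|\le(1-\sigma)|N(F)|$. Some vertex of $X$ has at most $\sigma\eps^2k^2/|X|\le\sigma|X|/2$ neighbors in $F$, and we can remove these from $F$. So $|F|\le(1-\sigma/2)|N(F)|$ in all cases.

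Put $g=\lceil4/\sigma\rceil$. By Hall's Theorem, the edges between the unsafe terminals and $X$ have non-negative integer weights with sum $g$ at each terminal and at most $g-1$ at each vertex of $X$. After cancelling cycles, the support is a forest. Root each of its components in $X$. Every terminal has a child. Along a descending chain of terminals with one child each, the weight of the edge to the child strictly increases.

At each terminal with at least two children, keep two child edges and delete its other edges. Every terminal now has degree $2$, and every component has at most $M=M(\sigma)$ vertices. In each component choose a random vertex of $X$, and let $\mu$ be the matching of the terminals that misses it.

Let $U$ be the closure of $U_0$ under condition (ii) of Lemma~\ref{complete}. A vertex is the anchor of at most $p$ terminals, so at most $2p^t|U_0|$ terminals enter $U$ within $t$ rounds. From a terminal that enters later we can go back $t$ times, each time passing to the terminal matched to its anchor. This visits at least $t/M$ components. On each first visit, the anchor is unmatched with probability at least $1/M$. Hence
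\[
\mathbb E|U|\le8p^t\xi k+(1-1/M)^{t/M}k .
\]
Take $t$ large and then $\xi$ small. Some $\mu$ has $(p+1)|U|\le d/20$, and Lemma~\ref{complete} gives the knit.
\end{proof}

\section{Large sides contain bounded pieces}\label{pieces}

We first find a region that no nearly minimum cut divides.

\begin{lemma}\label{zone}
Let $0<\sigma\le\eps$. There is a non-empty $Z\subseteq X_0$ with $|N(Z)|\le\ell+3\sigma k$ such that every $B\subseteq X_0$ that meets $Z$ and has $|N(B)|\le\ell+\sigma k$ satisfies $|Z-B|\le k$.
\end{lemma}

\begin{proof}
Let $A\subseteq X_0$ be a smallest non-empty set with $|N(A)|\le\ell+\sigma k$. Let $Z\subseteq A$ be a minimal non-empty set with $|N(Z)|\le\ell+3\sigma k$. Suppose that $B$ violates the conclusion. Then $Z-N[B]\ne\emptyset$. Also $|B-A|\ge|A-B|>k$, so $B-N[A]\ne\emptyset$.

Let $a,b,c$ count the vertices of $N(B)$ in $A$, in $N(A)$, and elsewhere. The sets $B-N[A]$ and $V(G)-N[A\cup B]$ each have at least $\ell$ neighbors, so $2\ell\le|N(A)|+b+2c$. Hence $2a+b\le\ell+3\sigma k$. Therefore
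\[
|N(Z\cap B)|+|N(Z-N[B])|\le|N(Z)|+2a+b\le2(\ell+3\sigma k),
\]
contrary to the minimality of $Z$.
\end{proof}

The next proof uses a sublinear expansion argument in the style of Koml\'os and Szemer\'edi~\cite{KSz96}.

\begin{lemma}\label{bounded}
Let $1/C\ll\gamma,\eps$. Suppose that $G_0$ has no minor of average degree at least $48k$. Let $Z\subseteq X_0$ satisfy $|Z|>Ck$ and $|N(Z)|\le k$. Then there are disjoint sets $Y\subseteq Z$ and $Q\subseteq V(G_0)$ with $\max(|Q|,k)/\gamma\le|Y|\le Ck$ such that either
\begin{enumerate}
\item[(I)] $N(Y)\subseteq Q$, or
\item[(II)] every vertex of $Y$ has at least $(1-\eps)k$ neighbors in $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $1/C\ll1/C_0\ll\gamma'\ll\nu\ll\gamma$. Let $Y\subseteq Z$ be minimal with $|Y|\ge C_0k$ and
\[
|N(Y)|\le\gamma'\bigl(1+(|Y|/k)^{-1/40}\bigr)|Y| .
\]
If $|Y|\le Ck$, then (I) holds. Otherwise put $H=G[N[Y]]$, $n=|V(H)|$ and $\lambda=(n/k)^{1/20}$.

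The graph $H$ has no cut of order at most $n/\lambda$ with both sides of size at least $\nu n$. Indeed, the two parts of $Y$ would have size at most $(1-\nu/2)|Y|$ each, and at most $|N(Y)|+2n/\lambda$ neighbors in total. One of them would contradict minimality. An $n$-vertex graph with no $K_t$-minor has a cut of order at most $t^{3/2}\sqrt n$ with sides of size at most $2n/3$~\cite{AST90}. Hence $n<k^4$.

\smallskip\emph{Case 1: deleting any $10\nu n$ vertices from $H$ leaves more than $\eps kn/10$ edges, and hence a vertex of degree at least $\eps k/5$.}

For every $U$ with $|U|\le n/(2\lambda)$, the graph $H-U$ has a connected subgraph of radius at most $\lambda^2$ that misses at most $3\nu n$ vertices of $H$. To see this, grow a ball around a vertex of degree at least $\eps k/5$, starting at radius $1$, until its boundary is at most $1/(2\lambda)$ times its size. Remove the ball and its boundary, and repeat until the balls have $\nu n$ vertices in total. Fewer than $\nu n$ vertices then remain, so the last ball is as required.

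Put $m=\lambda^4$, $h=n/(8m\lambda^3)$ and $d=\eps k/(50\lambda^3)$. We build at most $2h$ disjoint connected sets. Each consists of $m$ \emph{chosen} vertices, joined to the center of such a ball, where $U$ is the union of the earlier sets.

In the first phase, call a vertex \emph{done} if it is adjacent to chosen vertices of $d$ different sets. While fewer than $5\nu n$ vertices are done, choose the $m$ vertices one at a time. Each is to have degree at most $48k/\nu$, and at least $\eps k/5$ neighbors that are neither done nor adjacent to an earlier choice for this set. This is possible, since at most $10\nu n$ vertices are excluded. As $hm\eps k/5>dn$, this phase ends within $h$ sets.

In the second phase, build $h$ more sets. Each chosen vertex is now done, and supplies $d/2$ further adjacent sets from the first phase. This is possible, since at most $96m^2k/\nu\le\nu n$ vertices are adjacent to chosen vertices of $d/2$ of the sets already supplied. We obtain a minor of average degree at least $md/2\ge48k$, a contradiction.

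\smallskip\emph{Case 2: some $Q$ with $|Q|\le10\nu n$ meets all but $\eps kn/10$ edges of $H$.}

At least $n/3$ vertices $x\in Y-Q$ have a set $N_x$ of $(1-\eps/2)k$ neighbors in $Q$. Process them in turn, building a minor $M$ on $Q$. If some $u\in N_x$ has more than $\eps k/8$ non-neighbors in $N_x$, contract $x$ onto $u$. This happens at most $192|Q|/\eps\le n/6$ times.

Order $Q$ so that each vertex has at most $48k$ later neighbors in $M$. If $x$ was not contracted, then each of the first $\eps k/8$ vertices of $N_x$ has at least $(1-\eps)k$ later neighbors in $N_x$. Some $u$ plays this role for at least $\eps k/(480\nu)\ge48k/\gamma$ vertices $x$. Then $48k/\gamma$ of these vertices and the later neighbors of $u$ satisfy (II).
\end{proof}

We now pass to a piece whose whole boundary is almost linked to each of its large subsets.

\begin{lemma}\label{piece}
For all $\Lambda\ge2$, $\delta\in(0,1)$ and increasing functions $f\ge1$, there is $\gamma>0$ with the following property. Let $Y_0$ and $O$ be disjoint sets in a digraph, with $|Y_0|\ge\max(|\partial Y_0|,k)/\gamma$. Then there are $Y\subseteq Y_0$ and $m\ge1$ such that the following hold, where $Q=\partial Y$ and $H$ is the undirected graph on $Y\cup Q$ formed by the arcs with head in $Y$.
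\begin{enumerate}
\item[(a)] $|Y|\ge f(m)\max(|Q|,k)$.
\item[(b)] Every cut $(A,R,B)$ of $H$ with $|R|\le2k$ and $|A\cap Y|\ge mk$ satisfies
\[
|(B\cap Q)-O|+\Lambda|B\cap O|\le|R\cap Y|+\delta k .
\]
\item[(c)] Every $F\subseteq Q\cap O$ has at least $\Lambda|F|/2$ out-neighbors in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give weight $\Lambda/k$ to the vertices of $O$ and $1/k$ to all others. Let $b(Y)$ be the weight of $\partial Y$, and put $a=5\Lambda$. Define $\Phi\ge1$ recursively on $[-\delta,2a)$ so that $\Phi(x)-x$ is increasing and $\Phi(x)\ge2af(\Phi(x-\delta))$ for $x\ge0$. Let $m_0$ be an upper bound for these values. For $x\ge2a$ put $\Phi(x)=L(x-a)$, with $L$ very large.

Let $Y\subseteq Y_0$ be minimal with $|Y|\ge\Phi(b(Y))k$; it exists when $\gamma$ is small. Put $b=b(Y)$. Let $m=\Phi(b-\delta)$ if $b<2a$, and $m=m_0$ otherwise. Then (a) holds. So does (c), since otherwise we could remove the out-neighbors of $F$ from $Y$.

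Suppose that a cut violates (b). Then $b(A\cap Y)\le b-\delta$, so $|A\cap Y|<\Phi(b-\delta)k$. Hence $b\ge2a$, and $b(A\cap Y)\ge2a$ by the choice of $m$. If $b(B\cap Y)<2a$, then
\[
|A\cap Y|\ge|Y|-(m_0+2)k\ge\Phi(b-\delta)k ,
\]
a contradiction. Otherwise, $b(A\cap Y)+b(B\cap Y)\le b+4\Lambda$ gives
\[
|Y|/k<L(b+4\Lambda-2a)+2<\Phi(b),
\]
again a contradiction.
\end{proof}

\begin{lemma}\label{sinks}
Let $H$ be a graph whose vertex set is partitioned into $Y$ and $Q$. Let $\kappa\le k$ and $m\ge1$. Suppose that every non-empty subset of $Y$ has at least $\kappa$ neighbors. Suppose also that every cut with $|R|\le k$ and $|A\cap Y|\ge mk$ has $|B\cap Q|\le|R\cap Y|+\delta k$. Then all but $5m|Q|/\delta$ vertices $z\in Y$ satisfy
\[
|N(A)|\ge\min(|T|,\kappa)-\delta k\qquad\text{whenever }z\in A\text{ and }T\subseteq Q-A .
\]
\end{lemma}

\begin{proof}
The conclusion can fail only if $z$ lies in a set $A$ with $|A\cap Y|<mk$ and $|N(A)|<\kappa-\delta k$. For each such $z$, choose such a set $A_z$ minimizing $|N(A_z)|$, and then $|A_z|$. It contains more than $\delta k$ vertices of $Q$.

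Since $|N[A_z]\cap Y|\le2mk$, we can select a $1/(5mk)$ fraction of these vertices so that $z'\notin N[A_z]$ for distinct selected $z,z'$. By \eqref{posi} and minimality, their sets $A_z$ are disjoint. So at most $|Q|/(\delta k)$ vertices are selected.
\end{proof}

\section{Large sides are knitted}\label{large}

\begin{proof}[Proof of Theorem~\ref{side}]
Suppose that $(G_0,S_0)$ is not knitted. Choose
\[
\beta\ll1/C\ll\gamma\ll\delta\ll\eta\ll\sigma\ll\eps,\qquad p=\Lambda=2\lceil\eta^{-2}\rceil .
\]
Take $Z$ from Lemma~\ref{zone}. A non-empty subset of $Z$ with the fewest neighbors gives a configuration, so $|Z|>Ck$ by Theorem~\ref{smallthm}. Lemmas~\ref{minor} and~\ref{bounded} now give sets $Y$ and $Q$. Put $n=|Y\cup Q|$.

Let $J$ be a $\beta$-clean subgraph of $G[Y\cup Q]$ in case (I), and of the bipartite graph between $Y$ and $Q$ in case (II). Every vertex of $Y$ has degree at least $(1-2\eps)k$ in $J$.

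\smallskip\noindent\textbf{Step 1: Reducing the other edges to a forest.}
Put $g=\lceil|Y|/(\sigma k)\rceil$. Take a maximal family of disjoint $g$-subsets of $Y$, each within a cluster, and let $a(A)\le\sigma k$ count those that meet $A$.

Among the subsets of $X_0$ that meet $Z$, let $X_1$ minimize $|N(X_1)|+a(X_1)$. Put $S_1=N(X_1)$ and $\ell_1=|S_1|$. Then $\ell\le\ell_1\le\ell+\sigma k$, so $|Z-X_1|\le k$. Move $Y-X_1$ to $Q$. Since $S_0$ is linked to $S_1$, it suffices to knit $S_1$ in $G[N[X_1]]$. We work in this graph from now on.

Replace the edges by arcs with head in $X_1$. An arc with head in $Y$ is \emph{loose} if its edge is not in $J$. We have
\begin{equation}\label{req}
|\partial A|+a(A)\ge\ell_1+a(X_1)\qquad\text{for all }A\subseteq X_1\text{ meeting }Z .
\end{equation}
Adding an auxiliary in-neighbor for each $g$-set puts us in the setting of Lemma~\ref{tight}. We delete loose arcs for as long as \eqref{req} holds. First we delete only pairs of opposite arcs inside $Y$, and then single arcs. Let $D$ be the resulting digraph, without the auxiliary vertices.

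By \eqref{sub}, $|N(Z\cap X_1)|\le\ell+4\sigma k$. Applying \eqref{sub} again, at every stage of the deletion,
\begin{equation}\label{trace}
|\partial(A\cap Z)|\le\ell+5\sigma k\qquad\text{for every tight set }A .
\end{equation}
In particular $A_v\cap Z\ne\{v\}$ for $v\in Y$. So at most one loose arc of $D$ enters each vertex.

\begin{claim}\label{forest}
After moving at most $2|Q|/\eps$ vertices from $Y$ to $Q$, the following hold in $D$.
\begin{enumerate}
\item[(a)] $\partial Y\subseteq Q$, and every non-empty subset of $Y$ has more than $\ell+5\eps k$ in-neighbors.
\item[(b)] The loose arcs with head in $Y$ have an underlying forest, and each vertex is the tail of at most $|Q|/(\eps k)$ of them.
\end{enumerate}
\end{claim}

\begin{proof}
Consider case (II). Let $v$ be the head of a loose arc. By \eqref{trace}, $v$ has at least $\eps k$ $J$-neighbors $q$ in $A_v\cap Z$. For fixed $q$, the intersection $B$ of the corresponding sets $A_v$ is tight. Each corresponding $v$ lies in $\partial B$, or lies in $B$ and has a private in-neighbor in $\partial B$. So there are at most $2k$ of them, and at most $2|Q|/\eps$ heads in all. Move the heads to $Q$. Both assertions follow, since $Y$ is independent in $J$.

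Consider case (I). No non-empty $A\subseteq Z\cap X_1$ with $|A|\le Ck$ has $|\partial A|\le\ell+5\eps k$. Otherwise a non-empty subset of $A$ with the fewest in-neighbors would give a configuration for Theorem~\ref{smallthm}. This proves (a).

For the head $v$ of a loose arc, (a) and \eqref{trace} give $|A_v\cap Z\cap Q|\ge\eps k$. For arcs with a common tail these sets are disjoint, by Lemma~\ref{tight}(a) and (c). This bounds the out-degrees.

It remains to exclude a cycle $v_1v_2\dots v_r$ of loose edges inside $Y$ after the first phase of deletion. At that point we are dealing with an undirected graph. Each edge of the cycle is critical towards one of its ends, and each vertex receives at most one critical loose arc. So we may assume that all the arcs $v_{i-1}v_i$ are critical. Put $A_i=A_{v_i}$. By \eqref{trace} and the above, $|A_i\cap Z|>k$.

Suppose that $A_i$ and $A_{i+1}$ do not meet in $Z$. Then both $A_i-N[A_{i+1}]$ and $A_{i+1}-N[A_i]$ meet $Z$. The vertex $v_{i-1}$ lies in $N(A_i)-A_{i+1}$, and its only neighbor in $A_i$ is $v_i\in N(A_{i+1})$. So \eqref{posi} is strict for this pair, which contradicts \eqref{req}. Hence the two sets meet in $Z$. Lemma~\ref{tight}(c) now gives $A_{i+1}\subsetneq A_i$ for every $i$, which is impossible around a cycle.
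\end{proof}

\noindent\textbf{Step 2: A region that small cuts hardly cross.}
Let $\mathcal A$ be the family of sets $A\subseteq X_1$ that meet $Y$ and have $|\partial A|\le\ell_1+2\eta k$.

By \eqref{req}, such a set meets all but $2\eta k$ of the $g$-sets that meet $X_1$. Each vertex of $A$ in a $g$-set has at least $\eps k$ $J$-neighbors in $A$, so its cluster is adjacent to a cluster that is heavy for $A$. By (R), all but $\beta n$ vertices of such clusters lie in $A\cup\partial A$. Hence
\begin{equation}\label{most}
|Y-A|\le2\eta kg+k+3\beta n\le10\eta|Y|/\sigma\qquad(A\in\mathcal A).
\end{equation}

\begin{claim}\label{committee}
Some $A^*\subseteq X_1$ satisfies $|A^*\cap Y|\ge3|Y|/4$ and $|\partial A^*|\le\ell+\eps k$, and has $|A^*\cap\partial A|\le100\sqrt\eta k$ for every $A\in\mathcal A$.
\end{claim}

\begin{proof}
We use the stable committee theorem of Jiang, Munagala and Wang~\cite{JMW20}. It states that if voters rank finitely many candidates, then there is a set of at most $m$ candidates such that no candidate is strictly preferred to all of them by more than a $32/m$ fraction of the voters.

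For each $z\in Y$, take $\ell_1$ paths in $D$ from $S_1$ to $z$ that share only $z$. All these paths are the voters, and the members of $\mathcal A$ are the candidates. A path prefers $A$ to $A'$ if its last vertex outside $A$ comes later than its last vertex outside $A'$.

Take a committee with $m=\lceil\eta^{-1/2}\rceil$, and let $A^*$ be its intersection. The first two assertions follow from \eqref{most}, \eqref{sub} and \eqref{req}.

Let $A\in\mathcal A$ and $z\in A\cap A^*\cap Y$; this covers at least half of $Y$. All but $2\eta k$ vertices of $\partial A$ are the last vertex outside $A$ on one of the paths to $z$. All but $2m\eta k$ of these paths never leave a committee member after entering it. If such a path has its last vertex outside $A$ in $A^*$, then it prefers $A$ to the whole committee. So $|A^*\cap\partial A|\le64k/m+2(m+1)\eta k$.
\end{proof}

\noindent\textbf{Step 3: The reservoir.}
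Put $O=\partial A^*$. Let $B_0$ consist of $V_0$ and at most $\beta n$ further vertices, chosen so that the loose forest minus $B_0$ has components of size at most $1/\beta$. Remove from $Y\cap A^*$ the set $B_0$ and the heads of the loose arcs from $O$. The remaining set has size at least $|Y|/2$, and has $O(|Q|/\eps+k)$ in-neighbors.

Apply Lemma~\ref{piece} to this set and $O$ in $D-B_0$, with $f(m)=K_1m$, where $\gamma\ll1/K_1\ll\delta$. We get $Y_1,Q_1,H_1,m_1$. The graph $H_1$ is a frame with fixed set $O\cap Q_1$. Each of its cells contains at most one vertex of $Q_1$, and this vertex lies in $A^*$.

\begin{claim}\label{holes}
There are at least $\ell_1-101\eta^{3/2}k$ disjoint paths from $S_1$ that meet $H_1$ only at their ends. The set $T_1$ of these ends lies in $Q_1$ and avoids at least an $\eta$-fraction of the cells of each type.
\end{claim}

\begin{proof}
In $D-Y_1-B_0$, delete the arcs leaving $Q_1$. Make the vertices of $O\cap Q_1$ targets. For each type whose $t$ cells meet $Q_1$, add $\lfloor(1-\eta)t\rfloor$ targets, with arcs from all its vertices in $Q_1$.

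A minimum separator between $S_1$ and the targets consists of a set $R$ of vertices of $D$ and all the targets of some types. Let $r\le\ell_1$ be its size, and let $F\subseteq Q_1$ consist of the vertices of those types. The set $A$ of vertices that reach $Y_1$ in $D-(R\cup F\cup B_0)$ satisfies $F\subseteq\partial A$ and
\[
\ell_1\le|\partial A|\le r+\eta|F|+3\beta n .
\]
So $A\in\mathcal A$, and $|F|\le100\sqrt\eta k$ by Claim~\ref{committee}. The claim follows from Menger's Theorem.
\end{proof}

Let $W_0$ be an $\eta$-sample that avoids $T_1$. Each vertex of $Y_1$ has at least $6\eps k$ $J$-neighbors in $H_1-O$. By regularity, all but $O(\sqrt\beta n)$ vertices of $Y_1$ have at least $5\eps\eta k$ $J$-neighbors in $W_0$, and at least $(1-3\eps)k$ in $H_1-W_0$.

Delete the exceptional vertices. Let $W$ and $H'$ be what remains of $H_1[W_0]$ and $H_1-W_0$. Put $Y'=Y_1\cap V(H')$ and $Q'=Q_1\cap V(H')$. In applications of Lemma~\ref{copy}, the exceptional vertices are placed in $R$.

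\begin{claim}
$W$ is a $d$-reservoir for $d=\eps\eta k/10$.
\end{claim}

\begin{proof}
The average degree is large enough, since most vertices of $W$ lie in $Y_1$. Suppose that $W$ has a cut of order less than $d$ with both sides of size at least $2d$. Add $O\cap Q_1$ to the separator and apply Lemma~\ref{copy}. One side, say $\hat A$, has at least $m_1k$ vertices of $Y_1$. By Lemma~\ref{piece}(b),
\[
|\hat B\cap Q_1|\le d/\eta+2\delta k<|\hat B| .
\]
So $\hat B\cap Y_1$ is non-empty. It has at most $|O|+2d/\eta+4\delta k<\ell+5\eps k$ in-neighbors, contrary to Claim~\ref{forest}(a).
\end{proof}

All vertices of $Y'$ and of $W\cap Y_1$ are safe.

\smallskip\noindent\textbf{Step 4: A second piece, avoiding the reservoir.}
Apply Lemma~\ref{copy} to the $(1-\eta)$-sample complementary to $W_0$. Together with Lemma~\ref{piece}(b), it shows that every cut of $H'$ with $|R|\le k$ and $|A\cap Y'|\ge(m_1+1)k$ has
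\[
|B\cap Q'|\le|R\cap Y'|+2\delta k .
\]

Moreover, every non-empty $A\subseteq Y'$ has at least $\ell_1$ neighbors in $H'$. Otherwise $|A|\ge\eps k$ by the minimum degree, and the set $\hat A$ would contradict Claim~\ref{forest}(a).

Put $\kappa=|T_1|-2\delta k$. By Lemma~\ref{sinks}, there is a set $\Sigma\subseteq Y'$, containing all but $O(m_1|Q_1|/\delta)$ vertices of $H'$, such that every $A\subseteq V(H')-T_1$ meeting $\Sigma$ has at least $\kappa$ neighbors.

Replace the edges of $H'$ by arcs in both directions. Delete loose arcs with head in $\Sigma$ for as long as this bound holds for in-neighbors, and call the result $D'$. Suppose that two loose arcs still enter $v\in\Sigma$. By Lemma~\ref{tight}(b), $v$ has at least $\eps k$ neighbors in $A_v-\Sigma$, and each of these has at most $k$ neighbors in $\Sigma$. So there are at most $|V(H')-\Sigma|/\eps$ such vertices $v$. Remove them from $\Sigma$.

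By the choice of $K_1$, we can apply Lemma~\ref{piece} in $D'$ to the remaining set. We use $f(m)=10m/\delta$, and the unsafe vertices play the role of $O$. We get $Y_2,Q_2,H_2$, with the following properties.
\begin{enumerate}
\item[(P1)] Each component of the loose forest of $H_2$ has at most one vertex of $Q_2$.
\item[(P2)] The unsafe vertices $u\in Q_2$ have disjoint sets $P_u$ of $\Lambda/2$ neighbors in $Y_2$, by Lemma~\ref{piece}(c) and Hall's Theorem.
\item[(P3)] At least $5k/\delta$ vertices $z\in Y_2$ satisfy the conclusion of Lemma~\ref{sinks} in $H_2$.
\item[(P4)] There are $\kappa$ disjoint paths from $S_1$ to $Q_2$ that avoid $W$ and meet $H_2$ only at their ends.
\end{enumerate}
For (P4), apply Menger's Theorem in $D'$, and prepend the paths of Claim~\ref{holes}.

\smallskip\noindent\textbf{Step 5: The knit.}
Put $f=\ell_1-\kappa\le102\eta^{3/2}k$. We add the $f$ missing paths one at a time. We maintain a \emph{target set}, initially $V(H_2)\cup V(W)$, which the paths meet only at their ends. It always contains $Y_2$. So by \eqref{req} and the augmenting form of Menger's Theorem, we can add a path while keeping all the previous ends.

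Before each augmentation, remove from the target set every vertex of $W\cap Q_1$ all of whose neighbors in $W$ are ends. After it, treat the new end $v$ as follows.
\begin{itemize}
\item If $v\in W\cap Q_1$, prolong its path to an unused neighbor in $W$, which lies in $Y_1$. Remove $v$ from the target set.
\item If $v\in P_u$ and $u$ is in the target set, remove $u$ from that set. If $u$ was an end, prolong its path to another vertex of $P_u$.
\end{itemize}
Let $T$ be the final set of ends. At most $2f$ of them lie outside $Q_2$, and these are safe. Each unsafe $u\in T$ has $P_u\cap T=\emptyset$. The part $W'$ of $W$ that remains in the target set and avoids $T$ arises by deleting at most $2f$ vertices and then some isolated vertices.

Transfer the given partition of $S_1$ to $T$. Restrict it to $T\cap Q_2$, and split it into parts of size at most $p$, creating at most $k/p$ additional parts. Form a network with terminals $T\cap Q_2$ as follows. Delete from $H_2$ the at most $3f$ vertices that are ends in $Y_2$ or have left the target set. On the remaining vertices, use the loose edges and all edges of $J$ that do not join two terminals.

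By (P1) this is a network. By (P3) and Lemma~\ref{fan}(c), it has at least $k/\delta$ $(\rho,\tau)$-sinks, where $\tau=O(\eta^{3/2})$. Since $w(X)\le k$ in \eqref{dual}, Lemma~\ref{fan}(a) and (b) give a partial knit for the partition of $T$ with defect $O(\eta^{3/2}k)$. Here the implied constants are absolute. The partial knit avoids $W'$.

For each unsafe $u\in T$, choose $\mu(u)\in P_u$ at random. The expected number of terminals whose anchor is chosen is at most $2k/\Lambda$. The trees have at most $k$ leaves, so also
\[
\mathbb E\sum_u\max(\deg\mu(u)-2,\,0)\le2k/\Lambda .
\]
Let $U$ consist of the terminals whose anchor is chosen, together with the $O(\eta^{3/2}k)$ terminals required by Lemma~\ref{complete}(i). For some $\mu$,
\[
\sum_{u\in U}(1+\deg\mu(u))=O(\eta^{3/2}k).
\]
Since $d=\eps\eta k/10$ and $\eta\ll\eps$, Lemma~\ref{complete} gives a knit for $T$ inside the target set. Together with the paths from $S_1$, this is a knit for the given partition of $S_1$. So $(G_0,S_0)$ is knitted, a contradiction.
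\end{proof}

\begin{thebibliography}{99}
\bibitem{AST90} N. Alon, P. Seymour and R. Thomas, A separator theorem for nonplanar graphs, \emph{J. Amer. Math. Soc.} 3 (1990), 801--808.
\bibitem{BT96} B. Bollob\'as and A. Thomason, Highly linked graphs, \emph{Combinatorica} 16 (1996), 313--320.
\bibitem{D60} G. A. Dirac, Trennende Knotenpunktmengen und Reduzibilit\"at abstrakter Graphen mit Anwendung auf das Vierfarbenproblem, \emph{J. Reine Angew. Math.} 204 (1960), 116--131.
\bibitem{JMW20} Z. Jiang, K. Munagala and K. Wang, Approximately stable committee selection, \emph{Proc. 52nd ACM STOC} (2020), 463--472.
\bibitem{Ka96} J. Kahn, A linear programming perspective on the Frankl--R\"odl--Pippenger theorem, \emph{Random Structures Algorithms} 8 (1996), 149--157.
\bibitem{K07} K. Kawarabayashi, On the connectivity of minimum and minimal counterexamples to Hadwiger's Conjecture, \emph{J. Combin. Theory Ser. B} 97 (2007), 144--150.
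\bibitem{KY26} K. Kawarabayashi and G. Yu, Connectivities for $k$-knitted graphs and for minimal counterexamples to Hadwiger's Conjecture, arXiv:2606.01586.
\bibitem{KS96} J. Koml\'os and M. Simonovits, Szemer\'edi's Regularity Lemma and its applications in graph theory, in \emph{Combinatorics, Paul Erd\H{o}s is Eighty}, Vol. 2 (1996), 295--352.
\bibitem{KSz96} J. Koml\'os and E. Szemer\'edi, Topological cliques in graphs II, \emph{Combin. Probab. Comput.} 5 (1996), 79--90.
\bibitem{LLRY25} M. Lafferty, R. Liu, M. Rolek and G. Yu, Connectivity of contraction-critical graphs, arXiv:2509.07144.
\bibitem{LRY19} R. Liu, M. Rolek and G. Yu, Minimum degree condition for a graph to be knitted, arXiv:1811.07482.
\bibitem{L73} L. Lov\'asz, Connectivity in digraphs, \emph{J. Combin. Theory Ser. B} 15 (1973), 174--177.
\bibitem{M68} W. Mader, \"Uber trennende Eckenmengen in homomorphiekritischen Graphen, \emph{Math. Ann.} 175 (1968), 243--252.
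\bibitem{M72a} W. Mader, Existenz $n$-fach zusammenh\"angender Teilgraphen in Graphen gen\"ugend grosser Kantendichte, \emph{Abh. Math. Sem. Univ. Hamburg} 37 (1972), 86--97.
\bibitem{M72b} W. Mader, Ecken vom Grad $n$ in minimalen $n$-fach zusammenh\"angenden Graphen, \emph{Arch. Math.} 23 (1972), 219--224.
\bibitem{NS26} S. Norin and R. Steiner, A proof of the linear Hadwiger conjecture, arXiv:2610.05291.
\bibitem{O26} OpenAI, A counterexample to Hadwiger's conjecture, preprint (2026), github.com/openai/math.
\bibitem{RS98} B. Reed and P. Seymour, Fractional colouring and Hadwiger's conjecture, \emph{J. Combin. Theory Ser. B} 74 (1998), 147--152.
\bibitem{RS95} N. Robertson and P. Seymour, Graph minors XIII. The disjoint paths problem, \emph{J. Combin. Theory Ser. B} 63 (1995), 65--110.
\bibitem{RST93} N. Robertson, P. Seymour and R. Thomas, Hadwiger's conjecture for $K_6$-free graphs, \emph{Combinatorica} 13 (1993), 279--361.
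\bibitem{R18} M. Rolek, Graphs with no $K_9^=$ minor are 10-colorable, arXiv:1809.05975.
\bibitem{TW05} R. Thomas and P. Wollan, An improved linear edge bound for graph linkages, \emph{European J. Combin.} 26 (2005), 309--324.
\bibitem{T72} B. Toft, On separating sets of edges in contraction-critical graphs, \emph{Math. Ann.} 196 (1972), 129--147.
\bibitem{W37} K. Wagner, \"Uber eine Eigenschaft der ebenen Komplexe, \emph{Math. Ann.} 114 (1937), 570--590.
\end{thebibliography}

\end{document}
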